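# Adjoint bundles: the numerical criterion of optimal order

Claude

*Autonomous unpublished manuscript*

## Introduction.

Reider [R], Demailly [D], Ein–Lazarsfeld [EL], Angehrn–Siu [AS] and Kollár [K] have shown that the adjoint bundle $K_X+L$ of a nef and big line bundle on a projective $n$-fold is generated at a point $x$ as soon as the subvarieties through $x$ have large enough degree. The hypothesis takes the form
$$L^d\cdot Z\ge c_d^{\,d}\quad\text{for every subvariety } Z\ni x \text{ of dimension } d\ge1,\tag{$*$}$$
and the problem is to decide which sequences $(c_d)$ suffice. The general criterion of [K], 5.8, asks for $\sum d/c_d<1$. Later work, notably that of Helmke [He] and Ghidelli–Lacini [GL] and the recent proof of Fujita's freeness conjecture [O], is directed at thresholds of size at least $n$ in every dimension $d$.

We show that the question is governed by the harmonic sum $\sum 1/c_d$. For a nondecreasing sequence, $(*)$ implies generation at $x$ whenever
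$$\frac1{c_1}+\dots+\frac1{c_n}\le\frac14 .$$
If moreover $c_1\ge1$ and $c_d/d$ is nonincreasing, the implication is false whenever this sum is at least $4$. For such sequences the problem is thus solved up to an absolute factor; we do not determine the best constant. In particular, the hypothesis $L^d\cdot Z\ge\lambda^d d!$ suffices for $\lambda\ge e^2\lceil\log(n+1)\rceil$, where the earlier criteria need $\lambda$ of order $n$, and the logarithm cannot be removed. This is the analogue for projective varieties of the subspace flatness problem of Kannan–Lovász [KL] (see Reis–Rothvoss [RR]), and our examples are built on their simplex. The results extend to klt pairs and to the separation of points.

The idea of minimizing a log discrepancy plus the logarithm of an exponential sum, and of varying the minimizer along its centre, comes from [O], to which the case $Z=X$ of Theorem 3.1 should in substance be credited. A similar functional occurs in K-stability [HL]. The new point is to carry out the minimization relative to an arbitrary log canonical centre $Z$, so that the cost of cutting it down depends on $\dim Z$ and not on $n$. No result of [O] is used.

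## § 1. Energy of a valuation.

**1.0. Conventions.** Let $X$ be a smooth complex projective variety of dimension $n$. Subvarieties are closed and irreducible. A *valuation* is a quasi-monomial real valuation of $\mathbb C(X)$, possibly trivial. It *passes through* $y$ if its centre, viewed as a subvariety, contains $y$. For an effective $\mathbb Q$-divisor $B$, we write $A_B(v)=A_X(v)-v(B)$ for the log discrepancy.

Let $\pi:Y\to X$ be a log resolution of $B$ and of finitely many nonzero ideals. Each stratum $W$ of the resulting normal crossing divisor, including $Y$ itself, carries a simplicial cone of monomial valuations. Let $\mathcal C(Y,y)$ be the union of the cones for which $y\in\pi(W)$. On each cone, $A_B$ and the values on the given ideals are rational linear forms. Every valuation through $y$ retracts to an element of $\mathcal C(Y,y)$ which has the same values on these ideals and no larger log discrepancy ([JM], §§ 4–5). If $(X,B)$ is klt at $y$, then $A_B>0$ on $\mathcal C(Y,y)\setminus\{0\}$.

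Throughout §§ 1–2 we fix $B$, a very ample divisor $H$, a subvariety $Z$ and a rational number $\tau>0$. Let $Z^\circ\subset Z$ be the open set where $(X,B)$ is klt. Let $R_m$ be the image of $H^0(X,mH)$ in $H^0(Z,mH)$, and $N_m=\dim R_m$. For $s\in R_m$, let $\mathfrak a(s)\subset\mathcal O_X$ be the ideal generated by $I_Z$ and a lift of $s$. To a basis $s_1,\dots,s_{N_m}$ of $R_m$ we attach the ideals $\mathfrak a_j=\mathfrak a(s_j)$ and $\mathfrak a_0=I_Z$. When $Z=X$, we put $v(I_Z)=+\infty$ and omit the index $0$.

**1.1. Definition.** *For a valuation $v$ and a point $y\in Z^\circ$, set*
$$f_m(v)=\min_{\text{bases}}\ \sum_{j=0}^{N_m}e^{-v(\mathfrak a_j)},\qquad F_m(v)=A_B(v)+\log f_m\Big(\frac{\tau v}m\Big),\qquad \mu_m(y)=\inf_{v\text{ through }y}F_m(v).$$

The first minimum is attained by any basis compatible with the filtration $s\mapsto v(\mathfrak a(s))$. Some $s_j$ does not vanish at $y$, so $f_m(v)\ge1$ if $v$ passes through $y$. Using the trivial valuation for the upper bound, we get
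$$0\le\mu_m(y)\le\log(N_m+1).\tag{1}$$

**1.2. Proposition.** *The infimum $\mu_m(y)$ is attained, and for every real $c$ the set $\{\mu_m<c\}$ is Zariski closed in $Z^\circ$.*

**Proof.** Let $\mathcal F$ be the variety of complete flags $V=(V_j)$ of $R_m$, and put $\mathfrak b_j=\sum_{s\in V_j}\mathfrak a(s)$. Ordering a basis by decreasing values of $v$, one sees that $f_m(v)=\min_V\sum_j e^{-v(\mathfrak b_j)}$. Hence $\mu_m(y)=\inf_V\mu(y,V)$, where
$$\mu(y,V)=\inf_{v\text{ through }y}\Big(A_B(v)+\log\sum_j e^{-\tau v(\mathfrak b_j)/m}\Big).$$
This last infimum can be computed on $\mathcal C(Y,y)$, for a log resolution $Y$ of $B$, the $\mathfrak b_j$ and $\mathfrak m_y$. The function is continuous and proper there, so its infimum is attained.

Let $T\subset Z^\circ\times\mathcal F$ be closed and irreducible. After a generically finite base change and shrinking, these resolutions can be chosen in a family over $T$, with constant cone complex and constant linear forms. So $\mu$ is constant on a dense open subset of $T$. By Noetherian induction, $\mu$ is constructible and takes finitely many values. This proves the first assertion.

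Suppose that $\mu<c$ at the general point of $T$. We show that $\mu<c$ on all of $T$. Choosing a rational point of the common cone complex gives rational numbers $a,a_j\ge0$ with
$$a+\log\sum_j e^{-\tau a_j/m}<c,$$
such that at the general point $(y,V)$ of $T$ some valuation through $y$ has $A_B(v)=a$ and $v(\mathfrak b_j)=a_j$. If all the $a_j$ vanish, the trivial valuation works everywhere. Otherwise put $\mathfrak c=\sum_{a_j>0}\mathfrak b_j^{\,q/a_j}$, with $q$ sufficiently divisible. Then $\operatorname{lct}_y(X,B;\mathfrak c)\le a/q$ at the general point of $T$. By semicontinuity of log canonical thresholds ([La], 9.5.D), this holds at every point of $T$. A divisorial valuation $w$ computing the threshold, scaled so that $w(\mathfrak c)=q$, satisfies $A_B(w)\le a$ and $w(\mathfrak b_j)\ge a_j$. So $\mu<c$ on $T$.

Thus $\{\mu<c\}$ is closed. Its projection to $Z^\circ$ is closed too, since $\mathcal F$ is projective. ∎

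## § 2. Log canonicity of the minimizers.

**2.0.** Let $x\in Z^\circ$. Choose a valuation $v$ and a basis which realize $\mu_m(x)$, and a log resolution $Y$ of $B$ and the $\mathfrak a_j$. After retraction we may assume $v\in\mathcal C:=\mathcal C(Y,x)$. For $w\in\mathcal C$ write $w_j=\tau w(\mathfrak a_j)/m$, and put
$$p_j=e^{-v_j}\Big/\sum_i e^{-v_i},\qquad a(w)=A_B(w)-\sum_jp_jw_j .$$

**2.1. Proposition.** *We have $a\ge0$ on $\mathcal C$ and $a(v)=0$. In particular $\big(X,B\cdot\prod\mathfrak a_j^{\tau p_j/m}\big)$ is log canonical at $x$.*

**Proof.** The function $\Phi(w)=A_B(w)+\log\sum e^{-w_j}$ attains its minimum on $\mathcal C$ at every point of
$$\Sigma=\{w\in\mathcal C:\ A_B(w)=A_B(v),\ w_j=v_j\text{ for all }j\}.$$
On a cone containing a point of $\Sigma$, the differential of $\Phi$ at that point is $a$. Therefore $a=0$ on $\Sigma$, and $a\ge0$ on every cone which meets $\Sigma$. If $v=0$, this finishes the proof.

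Suppose $v\ne0$. Then $\sum p_jv_j=A_B(v)>0$, so we can define
$$b(w)=A_B(w)-A_B(v)\min_{v_j>0}\frac{w_j}{v_j}.$$
If $w\neq0$ and $b(w)\le0$, scale $w$ so that the minimum is $1$. Then $A_B(w)\le A_B(v)$ and $w_j\ge v_j$ for all $j$, and the minimality of $\Phi(v)$ forces $w\in\Sigma$. So $b\ge0$, with equality exactly on the rays through $\Sigma$.

Let $\mathcal K=\{A_B=1\}\subset\mathcal C$, a compact complex, and let $\Sigma'\subset\mathcal K$ be the rescaling of $\Sigma$. Assume that $a(w^0)<0$ for some $w^0\in\mathcal K$. For small $\eta>0$, the function $g=(1-\eta)a+\eta b$ is negative at $w^0$. The cones which meet $\Sigma$ cut out a neighbourhood of $\Sigma'$ in $\mathcal K$, and in this neighbourhood $\{g\le0\}$ equals $\Sigma'$. Hence $\{g\le0\}\subset\mathcal K$ is disconnected.

Approximate the coefficients of $g$ by rational numbers so as to obtain a function $g'\le g$, uniformly close to $g$, of the form
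$$g'(w)=A_B(w)-\sum_j t_j\,w(\mathfrak a_j)-t\,w\Big(\sum_{v_j>0}\mathfrak a_j^{q_j}\Big),\qquad t_j,t\in\mathbb Q_{>0},\quad q_j\in\mathbb Z_{>0}.$$
By compactness, $\{g'\le0\}$ is still disconnected. A toroidal modification $Y'$ of $Y$ resolves the last ideal. It subdivides $\mathcal K$ into simplices on which $g'$ is linear.

Now $g'$ is the log discrepancy function of an effective pair. The Kollár–Shokurov connectedness theorem ([KM], 5.48) says that the union of the divisors of $Y'$ with $g'\le0$ meets the fibre over $x$ in a connected set. So any two vertices with $g'\le0$ are joined by edges on which $g'\le0$. Every point of $\{g'\le0\}$ is joined, within this set, to such a vertex of its own simplex. Thus $\{g'\le0\}$ is connected, a contradiction. ∎

**2.2. Corollary.** *Suppose that $I_Z(mH)$ is globally generated. There is an effective $\mathbb Q$-divisor $D'\sim_{\mathbb Q}\tau H$ such that $(X,B+D')$ is log canonical at $x$. If $v\ne0$, it can be chosen so that the centre of $v$ is a log canonical centre of this pair.*

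**Proof.** Consider the probability vectors $(p'_j)$ for which $A_B(w)-\sum p'_jw_j$ is nonnegative on $\mathcal C$ and vanishes on the smallest cone containing $v$. They form a rational polytope, which is nonempty by 2.1. Take a rational point of it. Each $\mathfrak a_j(mH)$ is globally generated. Let $D_j$ be the average of a large number of general members of its linear system. By Bertini's theorem, $D'=\frac\tau m\sum p'_jD_j$ has the required properties. ∎

## § 3. Cutting down a log canonical centre.

**3.0.** Let $\Delta$ and $D$ be effective $\mathbb Q$-divisors such that $(X,\Delta)$ is klt at $x$ and $(X,\Delta+D)$ is log canonical at $x$. Let $Z\ni x$ be either $X$ or a log canonical centre of $(X,\Delta+D)$, and suppose $p=\dim Z\ge1$. We do not assume that $Z$ is minimal or normal.

**3.1. Theorem.** *Let $L$ be an ample $\mathbb Q$-divisor and $\tau>0$ a rational number. There are a rational $\varepsilon\in(0,1)$, an effective $D'\sim_{\mathbb Q}\tau L$ and a subvariety $C$ with $x\in C\subset Z$ such that:*

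a) *the pair $(X,\Delta+(1-\varepsilon)D+D')$ is log canonical at $x$, and $C$ is either $X$ or one of its log canonical centres;*

b) *either $C=\{x\}$, or $d=\dim C$ satisfies $\tau\,(L^d\cdot C)^{1/d}\le p+1$.*

**Proof.** Rescaling $L$ and $\tau$, we may assume that $L=H$ is very ample. For $1\le d\le p$, let $\gamma_d$ be the least positive integer with $\tau\gamma_d^{1/d}>p+1$. We choose, in this order, a small $\eta\in(0,1)$, a large integer $M$ and a small $\varepsilon$. We apply §§ 1–2 to $B=\Delta+(1-\varepsilon)D$, which is klt at $x$.

*Step 1. Choice of the degree.* Let $m\in\{1,\dots,M\}$ minimize $\mu_m(x)-(p+\eta)\log m$. Since $N_M=O(M^p)$, inequality (1) gives
$$-(p+\eta)\log m\le O(1)-\eta\log M .$$
So $m\to\infty$ as $M\to\infty$, uniformly in $\varepsilon$. In particular we may assume that $I_Z(mH)$ is globally generated.

Take $v$ as in 2.0, let $C$ be its centre, and put $\bar v=\tau v/m$. Assertion a) follows from 2.2. For $1\le k\le m$, the choice of $m$ gives
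$$F_k\Big(\frac km v\Big)\ge\mu_k(x)\ge F_m(v)+(p+\eta)\log\frac km .$$
As $A_B(v)\ge0$, we obtain
$$f_k(\bar v)\ge(k/m)^{p+\eta}f_m(\bar v).\tag{2}$$

*Step 2. The centre lies in $Z$.* Suppose $Z\ne X$. Let $E$ be a prime divisor over $X$ with centre $Z$ and $A_{\Delta+D}(E)=0$. Applying 2.1 to $\operatorname{ord}_E$ gives
$$\tau p_0/m\le A_B(E)=\varepsilon\operatorname{ord}_ED .$$
On the other hand $e^{-\bar v(I_Z)}\le(N_m+1)p_0$. So, once $M$ is fixed, we can take $\varepsilon$ small enough that
$$(N_M+1)\,e^{-\bar v(I_Z)}\le\eta.\tag{3}$$
In particular $v(I_Z)>0$, that is, $C\subset Z$. When $Z=X$, (3) holds trivially.

It remains to prove b). Suppose that $d=\dim C\ge1$ and $H^d\cdot C\ge\gamma:=\gamma_d$. We shall reach a contradiction.

*Step 3. Leading exponents.* Let $W\subset Y$ be the stratum which is the centre of $v$ on $Y$. Let $y$ be a general point of $W$, and $x'$ its image in $C$. By 1.2, we have $x'\in Z^\circ$ and
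$$\mu_m(x')\ge\mu_m(x).\tag{4}$$
The point $x'$ is smooth on $C$, the map $W\to C$ is smooth at $y$, and the only boundary components through $y$ are those containing $W$. Choose coordinates $(y_1,\dots,y_{n-d},z_1,\dots,z_d)$ at $y$ as follows. The $y_i$ include equations of these components. The $z_i$ are pulled back from functions which restrict to coordinates on $C$ at $x'$. Then $\bar v$ is monomial, and the weight $w(\alpha)$ of $y^\alpha z^u$ depends only on $\alpha$.

Order the exponents $(\alpha,u)$ first by $w(\alpha)$, then by $|u|=\sum u_i$, and then lexicographically. Trivialize $H$ near $x'$. If $s\in R_k$ satisfies $v(\mathfrak a(s))<v(I_Z)$, the least exponent in the expansion of a lift of $s$ does not depend on the lift. Let $S_{k,\alpha}\subset\mathbb N^d$ be the set of $u$ such that $(\alpha,u)$ arises in this way.

Choose one section for each such exponent, and add a basis of the subspace $\{s: v(\mathfrak a(s))=v(I_Z)\}$. This gives a basis of $R_k$ compatible with $v$. So, putting
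$$g_k=\sum_\alpha|S_{k,\alpha}|\,e^{-w(\alpha)},$$
we get from (3)
$$1\le g_k\le f_k(\bar v)\le g_k+\eta\qquad(1\le k\le m).\tag{5}$$

A section which does not vanish identically on $C$ restricts on $W$ to a nonzero function of $z$ alone. Hence $|S_{k,0}|$ is the Hilbert function $h_C(k)$ of $C$. Leading exponents add under multiplication, so
$$S_{k,\alpha}+S_{k',0}\subset S_{k+k',\alpha}.$$
As $H$ is very ample, $S_{1,0}$ contains $0$ and the unit vectors. Thus $S_{d,0}\supset\{0,1\}^d$.

Put $\ell_\alpha=|S_{m,\alpha}|^{1/d}$, and let $\mathbb E$ denote the mean for the probability weights $\ell_\alpha^de^{-w(\alpha)}/g_m$.

*Step 4. Lower bound for $\mathbb E\,\ell$.* Set $\beta=(\gamma/d!)^{1/d}$ and $m'=m-d-\gamma$. For $1\le k<m'$ we have
$$S_{m,\alpha}\supset S_{k,\alpha}+S_{m-k-d,0}+\{0,1\}^d .$$
By 6.1 and 6.3 of the appendix, $|S_{k,\alpha}|^{1/d}\le\big(\ell_\alpha-\beta(m'-k)\big)_+$. Together with (2) and (5), this yields
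$$\Big(\frac km\Big)^{p+\eta}-\eta\ \le\ \frac{g_k}{g_m}\ \le\ \mathbb E\Big(1-\frac{\beta(m'-k)}{\ell}\Big)_+^d .$$
Sum over $1\le k<m'$ and compare both sums with integrals:
$$\frac m{p+1+\eta}-\eta m-(d+\gamma+1)\ \le\ \frac{\mathbb E\,\ell}{(d+1)\beta}.\tag{6}$$

*Step 5. Upper bound for $\mathbb E\,\ell$.* For $t\ge0$, let $v_t$ be the monomial valuation which has the same weights as $v$ on the $y_i$ and weight $t$ on each $z_i$. It passes through $x'$, and $A_B(v_t)=A_B(v)+dt$.

Use the basis of $R_m$ chosen in Step 3. For small $t$, a basis element with exponent $(\alpha,u)$ satisfies $v_t(\mathfrak a(s))=v(\mathfrak a(s))+t|u|$. The values on the other ideals do not decrease. Hence
$$F_m(v_t)\le F_m(v)+t\Big(d-\frac{\tau}{m f_m(\bar v)}\sum_\alpha e^{-w(\alpha)}\sum_{u\in S_{m,\alpha}}|u|\Big)+O(t^2).$$
By (4), $F_m(v_t)\ge\mu_m(x')\ge F_m(v)$. The coefficient of $t$ is therefore nonnegative. With (5) and 6.2, this gives
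$$\frac d{d+1}\,(d!)^{1/d}\,\mathbb E\,\ell-\frac d2\ \le\ (1+\eta)\frac{dm}\tau.\tag{7}$$

Combining (6) and (7) and dividing by $dm$, we find
$$\gamma^{1/d}\Big(\frac1{p+1+\eta}-\eta-\frac{d+\gamma+1}m\Big)\le\frac{1+\eta}\tau+\frac1{2m}.$$
There are only finitely many pairs $(d,\gamma_d)$, and each satisfies $\tau\gamma_d^{1/d}>p+1$. So this inequality fails for all of them if $\eta$ is small and $M$ is large. ∎

## § 4. Generation theorems.

**4.0.** Let $0<c_1\le\dots\le c_n$. We put
$$\theta(c)=\min\ \sum_{i=0}^{r-1}\frac{d_{i+1}}{c_{d_i}},$$
where the minimum is taken over all chains of integers $1=d_0<d_1<\dots<d_r=n+1$.

**4.1. Proposition.** *Let $(X,\Delta)$ be klt at $x$, with $\Delta\ge 0$, and let $L$ be an ample $\mathbb Q$-divisor satisfying $(*)$ at $x$. For every $\theta'>\theta(c)$ there is an effective $D\sim_{\mathbb Q}tL$, with $t<\theta'$, such that $x$ is an isolated point of the non-klt locus of $(X,\Delta+D)$.*

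**Proof.** Take an optimal chain, and rational numbers $\tau_i>d_{i+1}/c_{d_i}$ with $\sum\tau_i<\theta'$. Start with $D=0$ and $Z=X$, and let $i$ decrease from $r-1$ to $0$.

Suppose that $\dim Z<d_{i+1}$. If $\dim Z<d_i$, do nothing. Otherwise apply 3.1 with $\tau=\tau_i$, and replace $(D,Z)$ by $((1-\varepsilon)D+D',C)$. The new centre has dimension $d<d_i$, because $d\ge d_i$ would give
$$\tau_i(L^d\cdot C)^{1/d}\ge\tau_ic_{d_i}>d_{i+1}\ge p+1 .$$
At the end, $(X,\Delta+D)$ is log canonical at $x$, the point $x$ is a log canonical centre, and $D\sim_{\mathbb Q}tL$ with $t<\theta'$.

Let $G$ be a small positive rational multiple of a general very ample divisor through $x$. For $\varepsilon>0$ small in terms of $G$, the pair $(X,\Delta+(1-\varepsilon)D+G)$ is not klt at $x$. By Bertini's theorem it is klt on a punctured neighbourhood of $x$. Taking the very ample divisor proportional to $L$ gives the result. ∎

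**4.2. Theorem.** *Let $\Delta$ be an effective $\mathbb Q$-divisor, $L$ a nef and big $\mathbb Q$-divisor, and $P$ a line bundle such that $P-(K_X+\Delta+L)$ is nef. Let $x_1,\dots,x_k$ be distinct points at which $(X,\Delta)$ is klt and $(*)$ holds. If $k\,\theta(c)<1$, the evaluation map*
$$H^0(X,P)\longrightarrow\bigoplus_{i=1}^kP|_{x_i}$$
*is surjective. This is so in particular if $\sum_{d}1/c_d\le1/(4k)$.*

**Proof.** Write $L\sim_{\mathbb Q}L_0+E$ with $L_0$ ample and $E$ effective. Replace $L$ by $(1-\varepsilon)L+\varepsilon L_0$, $\Delta$ by $\Delta+\varepsilon E$, and $c_d$ by $(1-\varepsilon)c_d$. For small $\varepsilon$ the hypotheses persist, so we may assume that $L$ is ample.

Let $S$ be a nonempty subset of the given points. As long as the pair is klt at some point of $S$, apply 4.1 at that point with $\theta'=1/k$, and add the resulting divisor to the boundary. After at most $k$ steps we have $D\sim_{\mathbb Q}tL$, with $t<1$, such that the non-klt locus of $(X,\Delta+D)$ contains $S$. The last point treated is isolated in this locus.

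Since $P-(K_X+\Delta+D)$ is ample, Nadel's theorem ([La], 9.4.8) gives $H^1(X,P\otimes\mathcal J(\Delta+D))=0$. So some section of $P$ is nonzero at that last point and vanishes on the rest of $S$. As $S$ is arbitrary, surjectivity follows by induction on $|S|$.

For the last assertion, take the chain formed by the powers of $2$ not exceeding $n$, followed by $n+1$. Its first term is $2/c_1<4/c_1$. For $i\ge1$,
$$\frac{d_{i+1}}{c_{d_i}}\le\frac{2^{i+1}}{c_{2^i}}\le4\sum_{2^{i-1}<d\le2^i}\frac1{c_d}.$$
Hence $\theta(c)<4\sum1/c_d$. ∎

**4.3. Corollary.** *Let $L$ be a nef and big line bundle, and put $\lambda_n=e^2\lceil\log(n+1)\rceil$.*

(i) *If $L^d\cdot Z\ge\lambda_n^d\,d!$ for every $Z\ni x$ of dimension $d\ge1$, then $K_X+L$ is generated at $x$.*

(ii) *If $L^d\cdot Z\ge(2\lambda_n)^d\,d!$ for every such $Z$ through a very general point, then $|K_X+L|$ defines a birational map.*

**Proof.** The sequence $c_d=\lambda(d!)^{1/d}$ is nondecreasing, and $c_d>\lambda(d+1)/e$. Take $d_{i+1}=\min(\lfloor e(d_i+1)\rfloor,n+1)$. Each term of the sum in 4.0 is then less than $e^2/\lambda$. We have $d_i\ge e^i$ until the chain reaches $n+1$, so there are at most $\lceil\log(n+1)\rceil$ terms. Thus $\theta(c)<\lambda_n/\lambda$. Apply 4.2 with $k=1$ and $k=2$. ∎

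**4.4. Example.** Let $L$ be ample, and suppose that $c_1(L)^d$ is divisible by $d!$ in integral cohomology for every $d$. This holds whenever $c_1(L)$ is a sum of products of two classes in $H^1(X,\mathbb Z)$. Then $K_X+mL$ is globally generated for $m\ge\lambda_n$, and it separates any $k$ points for $m\ge k\lambda_n$.

**4.5. Corollary.** *Let $L$ be an ample line bundle satisfying $(*)$ at $x$, with $\theta(c)<1$. Let $\rho:\widetilde X\to X$ be an unramified covering, finite or not. Then every square summable family of values on $\rho^{-1}(x)$ is taken by an $L^2$ holomorphic section of $\rho^*(K_X+L)$.*

**Proof.** The divisor $D$ of 4.1 defines a singular metric on $L$ whose curvature dominates a Kähler form and whose multiplier ideal is $\mathcal J=\mathcal J(D)$. By the $L^2$ Nadel theorem of Campana–Demailly ([CD], 4.4), the pull-back of $(K_X+L)\otimes\mathcal J$ has $H^1_{(2)}=0$. By the long exact sequence of $L^2$ cohomology ([CD], 3.2), every $L^2$ section of the pull-back of $(K_X+L)\otimes\mathcal O_X/\mathcal J$ therefore extends to $\widetilde X$. Finally, $\mathcal O_X/\mathcal J$ has a direct summand supported at $x$ which maps onto $\mathcal O_X/\mathfrak m_x$. ∎

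## § 5. Optimality.

**5.0.** The examples below are toric. When $\ell_i$ is proportional to $i$, their polytope is the simplex of [KL].

**5.1. Proposition.** *Let $1\le\ell_1\le\dots\le\ell_n$ be integers with $\sum1/\ell_i\ge1$. There are a smooth projective $n$-fold $X$, a nef and big line bundle $L$ and a Zariski open set $X^\circ\simeq\mathbb C^n$ such that $H^0(X,K_X+L)=0$, while $L^d\cdot Z\ge\ell_1\cdots\ell_d$ for every $d$-dimensional subvariety $Z$ meeting $X^\circ$.*

**Proof.** The lattice simplex $Q=\{u\in\mathbb R_{\ge0}^n:\sum u_i/\ell_i\le1\}$ defines a polarized toric variety, whose chart at the vertex $0$ is $\mathbb C^n$. Let $X$ be a projective toric resolution which is an isomorphism over this chart, and let $L$ be the pull-back of the polarization. The space $H^0(X,K_X+L)$ has a basis indexed by the interior lattice points of $Q$. There are none, since $\sum1/\ell_i\ge1$.

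If $Z$ meets $\mathbb C^n$, there is a set $I$ of $d$ indices such that the coordinates $z_i$, $i\in I$, are algebraically independent on $Z$. The monomials in these coordinates with exponent in $kQ$ are sections of $kL$, and they are linearly independent on $Z$. Their number is asymptotic to $k^d\prod_{i\in I}\ell_i/d!$. As $L$ is nef, asymptotic Riemann–Roch gives $L^d\cdot Z\ge\prod_{i\in I}\ell_i\ge\ell_1\cdots\ell_d$. ∎

**5.2. Theorem.** *Let $1\le c_1\le\dots\le c_n$, with $c_d/d$ nonincreasing. Consider the assertion: for every smooth projective $n$-fold $X$ and every nef and big line bundle $L$ satisfying $(*)$ at a point $x$, the bundle $K_X+L$ is generated at $x$. This assertion is true if $\sum1/c_d\le1/4$, and false if $\sum1/c_d\ge4$.*

**Proof.** The first part is contained in 4.2. For the second, put $\ell_i=\lceil ec_i\rceil$. Then $\ell_i\le4c_i$, so $\sum1/\ell_i\ge1$. For $i\le d$ we have $\ell_i\ge e\,c_d\,i/d$, and therefore
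$$\ell_1\cdots\ell_d\ge(ec_d/d)^d\,d!\ge c_d^{\,d}.$$
Apply 5.1 with $x\in X^\circ$. ∎

**5.3. Remark.** Taking $\ell_i=\lambda i$ in 5.1 shows that 4.3 (i) fails if $\lambda_n$ is replaced by $\lambda=\lfloor1+\frac12+\dots+\frac1n\rfloor$. Likewise, for $c_d=\lambda d^a$ with $a\in[0,1)$ fixed, 5.2 shows that the least admissible $\lambda$ has order exactly $n^{1-a}$.

## § 6. Appendix: lattice points and Hilbert functions.

**6.1. Lemma.** *If $S,T\subset\mathbb Z^d$ are finite and nonempty, then*
$$|S+T+\{0,1\}^d|^{1/d}\ge|S|^{1/d}+|T|^{1/d}.$$

**Proof.** The sets $S+[0,1]^d$ and $T+[0,1]^d$ have volumes $|S|$ and $|T|$. Their sum is $(S+T+\{0,1\}^d)+[0,1]^d$. Apply the Brunn–Minkowski inequality. ∎

**6.2. Lemma.** *If $S\subset\mathbb N^d$ has $\ell^d>0$ elements, the mean of $|u|$ on $S$ is at least $\frac d{d+1}(d!)^{1/d}\ell-\frac d2$.*

**Proof.** The mean of $|u|$ on $S+[0,1]^d$ exceeds its mean on $S$ by $d/2$. Among subsets of $\mathbb R^d_{\ge0}$ of volume $\ell^d$, the mean is least for the simplex $\{|u|\le(d!)^{1/d}\ell\}$. There it equals $\frac d{d+1}(d!)^{1/d}\ell$. ∎

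**6.3. Lemma.** *Let $C\subset\mathbb P^N$ be a subvariety of dimension $d\ge1$, and let $\gamma\le\deg C$ be a positive integer. Then $h_C(k)\ge\gamma(k-\gamma)^d/d!$ for all $k\ge\gamma$.*

**Proof.** We may assume $N>d$. A general linear projection maps $C$ birationally onto a hypersurface of $\mathbb P^{d+1}$ of the same degree. The Hilbert function of this hypersurface is at most $h_C$. In degree $k\ge\gamma$ it is at least $\sum_{i=0}^{\gamma-1}\binom{k-i+d}{d}\ge\gamma(k-\gamma)^d/d!$. ∎

## Bibliography

**[AS]** U. Angehrn, Y.-T. Siu, *Effective freeness and point separation for adjoint bundles.* Invent. Math. **122** (1995), 291–308.

**[CD]** F. Campana, J.-P. Demailly, *Cohomologie $L^2$ sur les revêtements d'une variété complexe compacte.* arXiv:math/0002074.

**[D]** J.-P. Demailly, *A numerical criterion for very ample line bundles.* J. Diff. Geom. **37** (1993), 323–374.

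**[EL]** L. Ein, R. Lazarsfeld, *Global generation of pluricanonical and adjoint linear series on smooth projective threefolds.* J. Amer. Math. Soc. **6** (1993), 875–903.

**[GL]** L. Ghidelli, J. Lacini, *Logarithmic bounds on Fujita's conjecture.* Proc. London Math. Soc. **128** (2024).

**[HL]** J. Han, C. Li, *Algebraic uniqueness of Kähler–Ricci flow limits and optimal degenerations of Fano varieties.* Geom. Topol. **28** (2024).

**[He]** S. Helmke, *On Fujita's conjecture.* Duke Math. J. **88** (1997), 201–216.

**[JM]** M. Jonsson, M. Mustaţă, *Valuations and asymptotic invariants for sequences of ideals.* Ann. Inst. Fourier **62** (2012), 2145–2209.

**[KL]** R. Kannan, L. Lovász, *Covering minima and lattice-point-free convex bodies.* Ann. of Math. **128** (1988), 577–602.

**[K]** J. Kollár, *Singularities of pairs.* Proc. Sympos. Pure Math. **62**, Part 1 (1997), 221–287.

**[KM]** J. Kollár, S. Mori, *Birational geometry of algebraic varieties.* Cambridge University Press (1998).

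**[La]** R. Lazarsfeld, *Positivity in algebraic geometry II.* Springer (2004).

**[O]** OpenAI, *Fujita's freeness conjecture.* Preprint (2026), cited from memory.

**[R]** I. Reider, *Vector bundles of rank 2 and linear systems on algebraic surfaces.* Ann. of Math. **127** (1988), 309–316.

**[RR]** V. Reis, T. Rothvoss, *The subspace flatness conjecture and faster integer programming.* Proc. 64th IEEE FOCS (2023).
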